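\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathcal E}
\newcommand{\al}{\alpha}
\newcommand{\ba}{{\bar\alpha}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lx}{\langle\xi\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[A H\'enon equation on the Heisenberg group]{The Liouville exponent of a H\'enon equation on the Heisenberg group. Nonexistence and helical solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35B53, 35B33, 35R03, 35J61}
\keywords{Heisenberg group, H\'enon equation, Liouville theorem, Jerison--Lee identity}

\begin{abstract}
We study the equation
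\[-\Delta_Hu=|z|^au^p,\qquad a>0,\]
on the Heisenberg group $\Hn$, of homogeneous dimension $Q=2n+2$. Scaling, the Euclidean theory and the cylindrical case all suggest that there are no positive solutions for $p<\frac{Q+2+2a}{Q-2}$. We show that this is false. For $n\ge2$ there are none when $1<p\le\frac{Q+2}{Q-2}$. For $n\ge3$ and $a<2-4/n$ this range is sharp: bounded positive solutions, concentrated along a helix, exist for every slightly larger $p$. When $a$ is small they exist for all $p$ between the two exponents.
\end{abstract}

\maketitle

\section{Introduction}

Semilinear equations for the sub-Laplacian arise in CR geometry and in the study of the Folland--Stein inequality. Liouville theorems for them are the starting point of blow-up analysis. Such theorems are harder to obtain than in $\R^N$, because the method of moving planes is not available for functions without symmetry.

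This paper concerns positive solutions of the H\'enon equation
\begin{equation}\label{eq}
-\Delta_Hu=|z|^au^p\quad\text{in }\Hn,\qquad a>0,\quad p>1.
\end{equation}
Here $\Hn$ consists of the points $\xi=(z,t)\in\mathbb C^n\times\R$, $z=x+iy$, with the product $(z,t)(z',t')=(z+z',t+t'+2\Im z\cdot\bar z')$, and
\[\Delta_H=\sum_{j=1}^n(\partial_{x_j}+2y_j\partial_t)^2+(\partial_{y_j}-2x_j\partial_t)^2.\]
The dilations are $\delta_\mu(z,t)=(\mu z,\mu^2t)$, and $Q=2n+2$. The Kor\'anyi gauge $|\xi|=(|z|^4+t^2)^{1/4}$ gives the distance $|\xi'^{-1}\xi|$. A \emph{solution} is a continuous function that satisfies \eqref{eq} in the sense of distributions. Nothing is assumed at infinity. Two exponents will appear:
\[p_*=\frac{Q+2}{Q-2}=1+\frac2n,\qquad p_a=\frac{Q+2+2a}{Q-2}=p_*+\frac an.\]
The second is the one for which $\int|\nabla_Hu|^2$ and $\int|z|^au^{p+1}$ scale alike.

In $\R^N$, $N\ge3$, the equation $-\Delta u=|x|^au^p$ has no positive solution for $1<p<\frac{N+2+2a}{N-2}$. After partial results such as \cite{GS,PS}, this was proved by moving spheres; see \cite{GM}, and \cite{BQ,DQ}, which treat the fractional Laplacian. That method uses little more than the homogeneity of the weight, so it also applies to a power of the distance to a line. The corresponding statement for systems, the H\'enon--Lane--Emden conjecture, was recently proved in \cite{OAI}.

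On $\Hn$ the scalar equation without weight is now understood. Nonexistence for $p<p_*$ was proved for cylindrical solutions $u(|z|,t)$ in \cite{BP}, and in general by Ma and Ou \cite{MO}. The solutions for $p=p_*$ were classified by Jerison and Lee \cite{JL} under finite energy, and without it in \cite{CLMR} for $n=1$ and in \cite{Li} for $n\ge2$. Parts of the unweighted case of \cite{OAI} have been carried over to $\Hn$ in \cite{WZ,ZCWZ}. For \eqref{eq} without symmetry, the best range that we know of is $p\le\frac{Q+a}{Q-2}$. It comes from the test function method of Birindelli, Capuzzo Dolcetta and Cutr\`i \cite{BCC}.

The natural question is whether the Liouville theorem for \eqref{eq} holds in the whole range $1<p<p_a$. It does for cylindrical solutions (Proposition \ref{cyl}). Our first result removes the symmetry up to $p_*$.

\begin{theorem}\label{T1}
Let $n\ge2$, $a>0$ and $1<p\le p_*$. Then \eqref{eq} has no positive solution.
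\end{theorem}

Gidas and Spruck \cite{GS} observed that a subharmonic weight has a favorable sign in their integral identity. We show that the same is true of $|z|^a$ in the Jerison--Lee identity, once three correction terms are added.

One would expect the gap between $p_*$ and $p_a$ to be a defect of this method. Our main result shows that it is not, and answers the question in the negative.

\begin{theorem}\label{T2}
Let $n\ge3$ and $0<a_1<2-4/n$. There is $\eps_0=\eps_0(n,a_1)>0$ such that, whenever
\[0<a\le a_1\qquad\text{and}\qquad p_*<p<p_*+\eps_0,\]
equation \eqref{eq} has a bounded positive solution. This solution is invariant under a screw motion $(z_1,z',t)\mapsto(e^{i\theta}z_1,z',t+L)$. In particular, if also $a<n\eps_0$, there is a solution for every $p\in(p_*,p_a]$.
\end{theorem}

Thus, for $n\ge3$ and $0<a<2-4/n$, the Liouville property holds up to $p_*$ and fails immediately afterwards. The weight brings no gain at all. We add three comments.

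\medskip
i) The solutions are infinite chains of Jerison--Lee bubbles along an almost horizontal helix. Related constructions are \cite{LWX} for lattices of bubbles in $\R^N$, \cite{Af} for periodized bubbles in $\Hn$, and \cite{DFM} for slightly supercritical problems. The new point is the balance of forces. A straight chain in $\R^N$ exerts no sideways force on its members. A horizontal chain in $\Hn$ does, in either direction, when it is slightly tilted along $t$, and this force cancels that of the weight. It comes from the phase $2\Im z\cdot\bar z'$, which also obstructs the Euclidean arguments in \cite{WZ,ZCWZ}.

ii) The bound on $a$ is natural for solutions of this type. Average a screw invariant solution over the spheres $|z|=\mathrm{const}$ and over a period in $t$. The result satisfies $-\Delta v\ge|z|^av^p$ in $\R^{2n}$, which forces $p>\frac{2n+a}{2n-2}$. This number is below $p_*$ exactly when $a<2-4/n$.

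iii) We do not determine the Liouville exponent for $n\le2$ or for $a\ge2-4/n$. Theorem \ref{T2} also leaves open the problem with the weight $|\xi|^a$. It does show that the H\'enon--Lane--Emden theorem cannot be transferred to $\Hn$ by any argument that uses only the homogeneity of the weights.

\medskip
Section 2 collects the quoted results and the linear theory, which is used in both proofs. Theorem \ref{T1} is proved in Section 3 and Theorem \ref{T2} in Section 4. We write $\lx=1+|\xi|$ and $B_R=\{|\xi|<R\}$. The letters $c,C$ stand for positive constants whose values may vary.

\section{Integral form and the linearized equation}

We use Harnack's inequality for $\Delta_H$ plus a bounded potential \cite{CGL}, and the interior H\"older and Schauder estimates \cite{Fo}. They show that positive solutions are smooth off the axis $\{z=0\}$ and have continuous horizontal derivatives up to order two everywhere. They also show that locally bounded families of solutions are precompact. The Green operator of $-\Delta_H$ is
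\[\G h(\xi)=C_n\int|\xi'^{-1}\xi|^{-2n}h(\xi')\,d\xi'.\]
It is symmetric, and it commutes with left translations, with unitary rotations of $z$, and with $\iota(z,t)=(\bar z,-t)$.

\begin{lemma}\label{int}
A positive solution of \eqref{eq} satisfies $u=\G(|z|^au^p)$. In particular $u\ge c\lx^{-2n}$.
\end{lemma}

\begin{proof}
By the maximum principle, $\G(1_{B_R}|z|^au^p)\le u$ for every $R$. Hence $u-\G(|z|^au^p)$ is nonnegative and harmonic, so it is constant by Harnack's inequality. The constant is zero because $\G(|z|^a)=\infty$.
\end{proof}

The bubble
\[U=(2n)^n\big((1+|z|^2)^2+t^2\big)^{-n/2}\asymp\lx^{-2n}\]
satisfies $U=\G(U^{p_*})$. Put $V=p_*U^{p_*-1}\asymp\lx^{-4}$ and $U_\mu=\mu^nU\circ\delta_\mu$. Differentiating along dilations and left translations, we obtain solutions of $\psi=\G(V\psi)$:
\begin{gather*}
\psi_0=\partial_\mu U_\mu|_{\mu=1}=\frac{n(1-|\xi|^4)}{(1+|z|^2)^2+t^2}\,U,\qquad\psi_{2n+1}=\partial_tU,\\
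\psi_j=(\partial_{x_j}-2y_j\partial_t)U,\qquad\psi_{n+j}=(\partial_{y_j}+2x_j\partial_t)U\qquad(1\le j\le n).
\end{gather*}
All of them are $O(U)$. We quote four results.
\begin{itemize}
\item[(A)] \cite{MO} For $1<p<p_*$, the equation $-\Delta_Hv=v^p$ has no positive solution on $\Hn$.
\item[(B)] \cite{Li} For $n\ge2$, every positive solution of $-\Delta_Hv=v^{p_*}$ on $\Hn$ is a left translate of some $U_\mu$. We need this recent result only for the endpoint $p=p_*$ of Theorem \ref{T1}.
\item[(C)] \cite{MU} The solutions of $-\Delta_H\psi=V\psi$ in the completion of $C_c^\infty$ under $\|\nabla_H\cdot\|_{L^2}$ are the linear combinations of $\psi_0,\dots,\psi_{2n+1}$.
\item[(D)] \cite[Lemma 5.1]{PQS} Let $\Omega\subset\Hn$ be open and $M>0$ continuous on $\Omega$. If $M\operatorname{dist}(\cdot,\partial\Omega)>2j$ at some point, then this inequality holds at a point $\xi_j$ such that $M\le2M(\xi_j)$ on the ball of center $\xi_j$ and radius $j/M(\xi_j)$. The distance is $\infty$ when $\Omega=\Hn$.
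\end{itemize}

Let $\zeta_i$ be a multiple of $\chi(|\xi|)\psi_i$, where $\chi\ge0$ is a fixed cut-off. By parity under $\iota$ and under the maps $z_j\mapsto-z_j$, we can arrange that $\int\zeta_i\psi_j=\delta_{ij}$. Fix $\eta\in(0,1)$ and put $W=\lx^{-Q-\eta}$. Then $UV\le CW$ and $\G W\le CU$. Let $\mathcal X$ be the space of continuous functions, and $\mathcal Y$ the space of measurable functions, for which the norms
\[\|\phi\|_{\mathcal X}=\sup|\phi|/U,\qquad\|h\|_{\mathcal Y}=\operatorname*{ess\,sup}|h|/W\]
are finite. We write $c_i(h)=\int h\psi_i$.

\begin{lemma}\label{lin}
{\rm a)} For $h\in\mathcal Y$ there is a unique $\phi=\mathcal Rh\in\mathcal X$ with
\[\phi=\G\Big(V\phi+h-\sum_ic_i(h)\zeta_i\Big),\qquad\int\zeta_i\phi=0\ \text{ for all }i.\]
The operator $\mathcal R:\mathcal Y\to\mathcal X$ is compact. If $h_j$ is bounded in $\mathcal Y$ and $h_j\to h$ a.e., then $\mathcal Rh_j\to\mathcal Rh$ in $\mathcal X$.

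{\rm b)} Let $\phi=\G(V\phi+h)$ with $W\phi,\,Uh\in L^1$. Then $c_i(h)=0$ for all $i$. If also $\int\zeta_i\phi=0$ for all $i$, then
\begin{equation}\label{L1}
\int W|\phi|\le C\int U|h|.
\end{equation}
Moreover, \eqref{L1} holds for $\phi=\mathcal Rh$, $h\in\mathcal Y$.
\end{lemma}

\begin{proof}
a) Let $|h|\le W$. The part of $h$ outside $B_R$ has potential at most $CR^{-\eta/2}U$. The potentials of the parts inside $B_R$ are locally equicontinuous, and their quotients by $U$ have limits at infinity, uniformly in $h$. So $\G:\mathcal Y\to\mathcal X$ is compact. Together with dominated convergence, this shows that $\G$ has the stated continuity property.

Consequently $\phi\mapsto\phi-\G(V\phi)$ is Fredholm of index zero on $\mathcal X$. An element of its kernel is the potential of a function in $L^{2Q/(Q+2)}$, so it has finite energy. By (C), the kernel is spanned by the $\psi_i$. The range is annihilated by the $2n+2$ independent functionals $\varphi\mapsto\int V\psi_i\varphi$, hence it is their common null space. Since $\int V\psi_i\,\G h=c_i(h)$, part a) follows.

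b) For $g\in\mathcal Y$, Fubini's theorem gives $\int\phi g=\int(V\phi+h)\G g$. The choice $g=V\psi_i$ yields $c_i(h)=0$. Next put $h_0=W\operatorname{sgn}\phi$ and $\varphi=\mathcal Rh_0$, and choose $g=V\varphi+h_0-\sum c_i(h_0)\zeta_i$. Then $\int W|\phi|=\int h\varphi$ and $|\varphi|\le CU$, which proves \eqref{L1}. The last assertion follows because $|c_i(h)|\le C\int U|h|$.
\end{proof}

\section{The Liouville theorem}

Until the end of the proof of Theorem \ref{T1} we suppose that $n\ge2$, $1<p\le p_*$, and that \eqref{eq} has a positive solution $u$. We set
\[m=\frac{2+a}{p-1}>n,\qquad\tau=n(p_*-p)\ge0,\qquad K_r=|e_1+z/r|^a.\]
The first step is a bound away from the axis. At $p=p_*$ it rests on the balancing conditions for dilations and translations, familiar from the blow-up analysis in \cite{YL}.

\begin{lemma}\label{bound}
We have $u\le C|z|^{-m}$.
\end{lemma}

\begin{proof}
Suppose not, and apply (D) to $(|z|^au^{p-1})^{1/2}$ on $\{z\ne0\}$. Rescale about the points $\xi_j$ and rotate. We obtain positive solutions of
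\begin{equation}\label{resc}
-\Delta_Hv_j=K_{r_j}v_j^p\quad\text{in }\Hn,\qquad r_j\to\infty,
\end{equation}
that converge locally uniformly to a positive solution of $-\Delta_Hv=v^p$. If $p<p_*$, this contradicts (A).

Let $p=p_*$. The form of \eqref{resc} is preserved by a bounded left translation and dilation, followed by a rotation and by multiplication by a constant tending to $1$. By (B) we may therefore assume that $v_j\to U$. We may also assume that $\int\zeta_i(v_j-U)=0$ for all $i$. Indeed, as functions of the translation and dilation parameters, these integrals converge locally uniformly to a map with a nondegenerate zero at the identity, so Brouwer's degree applies. The final rotation preserves these conditions.

We drop the index $j$ and put $\phi=v-U$, $K=K_r$. By Lemma \ref{int}, $\phi=\G(V\phi+h)$ with $h=Kv^p-U^p-V\phi$. Also $\int Wv\le C\int UKv^p\le Cv(0)$, so Lemma \ref{lin} b) applies. Write $h=F+h'+h''$, where
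\[(F,h',h'')=\begin{cases}\big(K(v^p-U^p-V\phi),\ (K-1)U^p,\ (K-1)V\phi\big)&\text{in }B_{r/2},\\ \big(Kv^p,\ -U^p,\ -V\phi\big)&\text{elsewhere.}\end{cases}\]
Then $F\ge0$ by convexity, and on all of $\Hn$
\[h'=\frac ar\,x_1U^p+O\big(r^{-2}|\xi|^2U^p\big),\qquad U|h''|\le\frac Cr\,W|\phi|.\]
Let $I=\int UF$. From \eqref{L1}, after absorbing the term $h''$, we get $\int W|\phi|\le C(I+1/r)$.

Fix $R$ so that $\psi_0\le-\frac n2U$ outside $B_R$. In $B_R$ we have $F\le C\phi^2=o(|\phi|)$, so $\int_{B_R}UF=o(I+1/r)$. Since $\int x_1U^p\psi_0=0$,
\[0=c_0(h)\le-\frac n2I+o(I+1/r).\]
Hence $I=o(1/r)$. But then
\[0=c_1(h)=\frac ar\int x_1U^p\psi_1+o(1/r)=-\frac a{(p+1)r}\int U^{p+1}+o(1/r),\]
which is impossible.
\end{proof}

Lemmas \ref{int} and \ref{bound} give $m\le2n$, that is, $a\le2-2\tau$. So from now on
\begin{equation}\label{range}
0<a\le2,\qquad0\le\tau<1.
\end{equation}

Next we compute a weighted form of the identity of \cite{JL}, following the presentation in \cite{MO}. Let $Z_\al=\partial_{z_\al}+i\bar z_\al\partial_t$. We write $f_\al=Z_\al f$, $f_{\al\bar\beta}=Z_{\bar\beta}Z_\al f$ and $f_0=\partial_tf$, and we sum over repeated indices. The only nonzero commutator is $[Z_{\bar\beta},Z_\al]=2i\delta_{\al\beta}\partial_t$. Off the axis define
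\begin{gather*}
f=\tfrac1n\log u,\qquad k=a\log|z|,\qquad H=\frac{|z|^au^{p-1}}{4n^2}=\frac{e^{k+(2-\tau)f}}{4n^2},\\
P=f_\al f_\ba,\qquad s=P+H,\qquad g=s-if_0,\qquad\omega=He^{2(n-1)f}.
\end{gather*}
Equation \eqref{eq} becomes $f_{\al\ba}=-ng$. The Jerison--Lee tensors are
\begin{gather*}
D_{\al\beta}=f_{\al\beta}-2f_\al f_\beta,\qquad E_{\al\bar\beta}=f_{\al\bar\beta}+g\delta_{\al\beta},\qquad G_\al=if_{0\al}+gf_\al,\\
D_\al=D_{\al\beta}f_{\bar\beta},\qquad E_\al=E_{\al\bar\beta}f_\beta,\qquad S_\al=D_\al+E_\al,\\
J_\al=(s+2if_0)E_\al+(s-2if_0)D_\al-3if_0G_\al.
\end{gather*}

\begin{prop}\label{JLw}
Assume \eqref{range}. There are constants $b_1,b_2,b_3$ such that the field
\[\Theta_\al=e^{2(n-1)f}J_\al+\omega\,(b_1s-ib_2f_0+b_3H)\,k_\al\]
satisfies $\Re Z_\ba\Theta_\al\ge c\,|z|^{2a-2}u^{2p-2/n}$ for $z\ne0$.
\end{prop}

\begin{proof}
Put $\ell=k-\tau f$. The definitions give
\begin{equation}\label{first}
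H_\ba=H(2f_\ba+\ell_\ba),\qquad s_\ba=S_\ba+\bar gf_\ba+H\ell_\ba,\qquad if_{0\ba}=\bar gf_\ba-G_\ba.
\end{equation}
Differentiating the equation and commuting derivatives, we find
\begin{align*}
Z_\ba E_\al&=|E_{\al\bar\beta}|^2-(n-1)f_\al(S_\ba+G_\ba+H\ell_\ba),\\
Z_\ba D_\al&=|D_{\al\beta}|^2+f_\ba\big[(2-n)D_\al+(n+2)(G_\al-E_\al)-nH\ell_\al\big],\\
\Im Z_\ba G_\al&=\Im\big[Hf_\al\ell_\ba-f_\ba D_\al-(2n+1)f_\ba G_\al\big]-nH\ell_0.
\end{align*}
Insert these formulas in $\Re Z_\ba(e^{2(n-1)f}J_\al)$, noting that $f_\ba E_\al$ is real. The terms linear in $D,E,G$ that do not contain $\ell$ cancel, as in \cite{JL}. With $f_\al k_\ba=\Lambda_1+i\Lambda_2$, what remains is
\begin{multline}\label{main}
\omega^{-1}\Re Z_\ba(e^{2(n-1)f}J_\al)=\frac{\mathcal Q}H+\Re(k_\ba-\tau f_\ba)S_\al\\
+(2n-1)\tau sP+3n\tau f_0^2-(2n-1)s\Lambda_1+(4n+1)f_0\Lambda_2,
\end{multline}
where
\[\mathcal Q=s\big(|D_{\al\beta}|^2+|E_{\al\bar\beta}|^2\big)+|S_\al|^2+3|G_\al|^2+2\Re G_\ba(D_\al-E_\al).\]

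The last two terms of \eqref{main} have no sign, and the corrections are chosen to remove them. Let $\nu=2n+1-\tau$ and
\[\kappa=k_\al k_\ba=\frac{a^2}{4|z|^2},\qquad\kappa'=\kappa+k_{\al\ba}=\Big(1+\frac{2(n-1)}a\Big)\kappa\ge2\kappa.\]
From \eqref{first} and $\omega_\ba=\omega\,((\nu-1)f_\ba+k_\ba)$ we obtain
\begin{align*}
\omega^{-1}\Re Z_\ba(\omega sk_\al)&=\nu s\Lambda_1+f_0\Lambda_2-\tau H\Lambda_1+\Re k_\ba S_\al+\kappa's+\kappa H,\\
\omega^{-1}\Re Z_\ba(i\omega f_0k_\al)&=s\Lambda_1+\nu f_0\Lambda_2-\Re k_\ba G_\al,\\
\omega^{-1}\Re Z_\ba(\omega Hk_\al)&=(\nu+1-\tau)H\Lambda_1+(\kappa'+\kappa)H.
\end{align*}
All the terms with $\Lambda_1$ or $\Lambda_2$ disappear if
\[b_1+b_2=\frac{6n}{\nu-1},\qquad b_2-b_1=\frac{2n+2}{\nu+1},\qquad b_3=\frac{\tau b_1}{\nu+1-\tau}.\]
The first two numbers lie in $[3,4]$ and $[1,\frac65]$. Thus $\frac9{10}\le b_1\le\frac32$, $0<b_2\le\frac{13}5$ and $b_3\ge0$. Dropping some nonnegative terms, we arrive at
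\begin{multline*}
\omega^{-1}\Re Z_\ba\Theta_\al\ge\frac{\mathcal Q}H+\Re\big((1+b_1)k_\ba-\tau f_\ba\big)S_\al+b_2\Re k_\ba G_\al\\
+(2n-1)\tau sP+b_1\kappa(2s+H).
\end{multline*}

To bound $\mathcal Q$, use
\[P\big(|D_{\al\beta}|^2+|E_{\al\bar\beta}|^2\big)\ge|D_\al|^2+|E_\al|^2=\tfrac12|S_\al|^2+\tfrac12|D_\al-E_\al|^2\]
and $(3P+H)s\ge7PH$. They give
\[\mathcal Q\ge\frac{3P+H}{2P}|S_\al|^2+|G_\al|^2\ge\frac{7H}{2s}|S_\al|^2+|G_\al|^2.\]
The final inequality for $\mathcal Q$ also holds where $P=0$, since there $D_\al=E_\al=0$. Minimizing in $S_\al$ and $G_\al$, and using $\tau^2/7\le(2n-1)\tau$ and $s\ge H$, we get
\[\omega^{-1}\Re Z_\ba\Theta_\al\ge\Big(2b_1-\frac{(1+b_1)^2}7\Big)\kappa s+\Big(b_1-\frac{b_2^2}4\Big)\kappa H\ge\frac{\kappa H}{10}.\]
In the last step, the first coefficient is at least $0.9$ and the second is at least $-0.79$. Finally, $\omega\kappa H$ is a positive multiple of $|z|^{2a-2}u^{2p-2/n}$.
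\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Apply (D) to $u^{1/m}$ on $\Hn$. By Lemma \ref{bound}, the resulting points $\xi_j=(z_j,t_j)$ satisfy $|z_j|u(\xi_j)^{1/m}\le C$. Both \eqref{eq} and that lemma are invariant under translations in $t$ and under $u\mapsto\mu^mu\circ\delta_\mu$. Normalize so that $t_j=0$ and $u(\xi_j)=1$, and pass to the limit. We obtain a positive solution, again called $u$, with
\[u\le C(1+|z|)^{-m}.\]

The potential $|z|^au^{p-1}$ is now $O((1+|z|)^{-2})$. Apply Harnack's inequality and the interior estimates on balls of radius $(1+|z|)/2$. We apply the estimates to $u$, and also to $\partial_tu$, which solves the linearized equation. They give
\[|\nabla_H^jf|\le C(1+|z|)^{-j}\quad(j=1,2),\qquad|\nabla_H^jf_0|\le C(1+|z|)^{-2-j}\quad(j=0,1).\]
Therefore $|\Theta_\al|\le Cu^{2-2/n}|z|^{-1}(1+|z|)^{-4}$.

Let $\chi_T(t)$ be a cut-off equal to $1$ on $[-T,T]$ and supported in $[-T-1,T+1]$, with $|\chi_T'|\le2$. Integrate the inequality of Proposition \ref{JLw} against $\chi_T$ times a cut-off of $\{\delta<|z|<R\}$. The errors due to the latter are $O(\delta^{2n-2})$ and $O(R^{-4})$, so they vanish in the limit. Since $Z_\ba\chi_T=-iz_\al\chi_T'$, we obtain
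\begin{equation}\label{flux}
\int_{|t|<T}|z|^{2a-2}u^{2p-2/n}\le C\int_{T<|t|<T+1}u^{2-2/n}(1+|z|)^{-4}.
\end{equation}
The integrand on the right is at most $C(1+|z|)^{-2n-2}$, so the left side is bounded as $T\to\infty$. By Harnack's inequality, it follows that $u(z,t)\to0$ as $|t|\to\infty$ for each $z$. By dominated convergence the right side of \eqref{flux} then tends to zero. This contradicts $u>0$.
\end{proof}

For comparison we record the cylindrical case. The proof is the Euclidean one of \cite{BQ,DQ}, with the conclusion by eigenvalues used in \cite{BQ}, where it is credited to Wang, Li and Hong.

\begin{prop}\label{cyl}
For $1<p<p_a$, equation \eqref{eq} has no positive solution of the form $u(|z|,t)$.
\end{prop}

\begin{proof}
For $X=(Y,t)\in\R^{n+1}\times\R$ put $v(X)=u(|Y|^{1/2},t)$. Then $-\Delta v=qv^p$ in $\R^{n+2}$, with $q=\frac14|Y|^{a/2-1}\in L^{(n+2)/2}_{loc}$; the line $Y=0$ is removable. The Kelvin transform $v_\lambda=(\lambda/|X|)^nv(\lambda^2X/|X|^2)$ satisfies
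\[-\Delta v_\lambda=(\lambda/|X|)^\sigma qv_\lambda^p,\qquad\sigma=n(p_a-p)>0.\]
In the ball $|X|<\lambda$, the function $(v-v_\lambda)_+$ is a bounded subsolution of $-\Delta-pqv^{p-1}$ with zero boundary values, and the origin is removable for it. By Sobolev's inequality it vanishes whenever $\{v>v_\lambda\}$ has small measure in this ball.

This is the case for small $\lambda$. If $v_\lambda\ge v$ in the punctured ball, the inequality is strict because $\sigma>0$, so the condition also holds for nearby values of $\lambda$. Hence $v_\lambda\ge v$ in $|X|<\lambda$ for every $\lambda$. This gives $v\ge c|X|^{-n/2}$ for $|X|\ge1$. On a ball of radius $R/2$ centered at a point with $|Y|=R$, $t=0$, we then have $qv^{p-1}\ge cR^{\sigma/2-2}$. For large $R$ this exceeds the first Dirichlet eigenvalue of the ball, a contradiction.
\end{proof}

\section{Supercritical exponents and existence of the helix}

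In this section $n\ge3$, $0<a\le a_1$ and $p=p_*+\eps$, with $\eps>0$ small. We fix $\eta\in(0,\frac12)$ with $a_1+4/n\le2-2\eta$. Then, for $2\eps\le\eta$,
\begin{equation}\label{tail}
a+2(p-1)\le2-\eta.
\end{equation}
The constants depend only on $n$ and $a_1$. All limits as $\eps\to0$ are uniform in the remaining parameters.

\subsection{The chain of bubbles}
The chain is described by its spacing $d$, which is large, and its tilt $\beta\in[-1,1]$. Put
\[r=d^{2n+2},\qquad\theta=d/r,\qquad L=-2r^2\theta+\beta d^2,\]
and let $\Sigma(z_1,z',t)=(e^{i\theta}z_1,z',t+L)$. We move the point $o=(re_1,0)$ to the origin, and set $\gamma(\xi)=o^{-1}\Sigma(o\xi)$. The map $\gamma$ is an isometry. It commutes with $\G$ and preserves $K=|e_1+z/r|^a$. If $v$ is a $\gamma$-invariant solution of
\begin{equation}\label{goal}
v=\G(Kv^p),
\end{equation}
then $u(\xi)=r^{-a/(p-1)}v(o^{-1}\xi)$ is a $\Sigma$-invariant solution of \eqref{eq}.

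We have $\gamma^k(z,t)=\xi_k\cdot(e^{ik\theta}z_1,z',t)$, where $\xi_k=(\mathsf z_ke_1,\mathsf t_k)$ and
\[\mathsf z_k=r(e^{ik\theta}-1),\qquad\mathsf t_k=kL+2r^2\sin k\theta=k\beta d^2-2r^2(k\theta-\sin k\theta).\]
If $|k|\theta\le\pi$, then $|\mathsf z_k|\ge2|k|d/\pi$. Otherwise $|\mathsf t_k|\ge|k|rd\,(2-\theta-2/\pi)\ge|k|d^2$. In both cases
\begin{equation}\label{sep}
|\xi_k|\ge\tfrac12d|k|^{1/2}.
\end{equation}
By the triangle inequality it follows that, for all $\xi$ and $R$,
\begin{equation}\label{count}
\#\{k:|\gamma^k\xi|\le R\}\le C(1+R/d)^2.
\end{equation}

For a function $w$ we write $\widehat w=\sum_{k\in\mathbb Z}w\circ\gamma^k$ and $w^*=\widehat w-w$. Let
\[\Omega=\{\xi:|\xi|\le|\gamma^k\xi|\text{ for all }k\}\supset B_{d/4}.\]
For $j\ne k$, the set where $|\gamma^j\xi|=|\gamma^k\xi|$ is the zero set of a nonzero polynomial. So $\widehat{1_\Omega}=1$ a.e. Summing over dyadic shells with \eqref{count}, we get
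\begin{equation}\label{sum}
\widehat U\le CU(1+|\xi|/d)^2\quad\text{in }\Omega.
\end{equation}
In particular $\widehat U$ is bounded on $\Hn$.

We call a function \emph{symmetric} if it is invariant under $\iota$ and under $z'\mapsto-z'$. The first of these maps conjugates $\gamma$ to $\gamma^{-1}$, and the second commutes with $\gamma$. Hence $K$, $1_\Omega$ and $U^*$ are symmetric.

\begin{lemma}\label{inter}
In $B_{d/4}$ we have $U^*\le Cd^{-2n}$ and
\[U^*=Ad^{-2n}-Bd^{-2n-1}x_1+O(d^{-2n-2}\lx^2).\]
As $d\to\infty$, uniformly in $\beta$, the numbers $A$ and $B$ converge to
\[A_\infty(\beta)=\sum_{k\ne0}\frac{(2n)^n}{(k^4+k^2\beta^2)^{n/2}},\qquad B_\infty(\beta)=\beta\sum_{k\ne0}\frac{(2n)^{n+1}k^2}{(k^4+k^2\beta^2)^{n/2+1}}.\]
\end{lemma}

\begin{proof}
Let $k\ne0$ and $|\xi|<d/4$, so that $|\xi|\le|\xi_k|/2$. Then
\[U(\gamma^k\xi)=(2n)^n|\gamma^k\xi|^{-2n}+O(|\xi_k|^{-2n-2}).\]
By homogeneity and Taylor's formula, $|\gamma^k\xi|^{-2n}$ equals $|\xi_k|^{-2n}$, plus a linear form in $z$ of norm $O(|\xi_k|^{-2n-1})$, plus $O(|\xi|^2|\xi_k|^{-2n-2})$. We sum over $k$ using \eqref{sep}. By symmetry, only $x_1$ survives in the linear term. Its coefficient is computed from
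\[\frac{\partial}{\partial x_1}\Big|_{\xi=0}|\gamma^k\xi|^4=\frac2r|\mathsf z_k|^4+4r\,\mathsf t_k\sin k\theta.\]
For fixed $k$ we have $|\mathsf z_k|/d\to|k|$, $\mathsf t_k/d^2\to k\beta$ and $(r/d)\sin k\theta\to k$. So this derivative is $d^3(4k^2\beta+o(1))$. The terms of the series for $A$ and $B$ are $O(|k|^{-n})$ by \eqref{sep}, and the limits follow.
\end{proof}

The change of sign of $B_\infty$ at $\beta=0$ is the sideways force mentioned in the Introduction.

\subsection{A problem for a single bubble}
Suppose that $w=U+\phi$, with $\|\phi\|_{\mathcal X}\le\frac12$, satisfies $w=\G(1_\Omega K\widehat w^{\,p})$. Composing with $\gamma^k$ and summing over $k$, we see that $v=\widehat w$ is a bounded, positive, continuous, $\gamma$-invariant solution of \eqref{goal}. So it is enough to solve
\begin{equation}\label{red}
\phi=\mathcal R\E,\qquad c_i(\E)=0\ \text{ for all }i,\qquad\text{where }\ \E=1_\Omega K\widehat w^{\,p}-U^{p_*}-V\phi.
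\end{equation}
If $\phi$ is symmetric, then so are $\E$ and $\mathcal R\E$. In that case $c_i(\E)=0$ for $i\ge2$, by parity. The two remaining conditions will determine $d$ and $\beta$.

Put
\[\mu_1=\frac n{p_*+1}\int U^{p_*+1},\qquad\mu_2=\int U^{p_*}.\]
Choose $\lambda_0>1$ so that, for all $\beta\in[-1,1]$, the quantity $\mu_1-n\mu_2A_\infty(\beta)\lambda^{-2n}$ is negative at $\lambda=1/\lambda_0$ and positive at $\lambda=\lambda_0$. We take
\[d=\lambda d_0,\qquad d_0=\eps^{-1/(2n)},\qquad\lambda\in[1/\lambda_0,\lambda_0].\]
Let $\mathcal C$ be the closed convex set of symmetric functions $\phi\in\mathcal X$ with
\[\|\phi\|_{\mathcal X}\le d_0^{-3/2},\qquad\int W|\phi|\le d_0^{-2n+1/4}.\]

\begin{lemma}\label{est}
For $\phi\in\mathcal C$ and $\eps\to0$,
\begin{gather}
\|\E\|_{\mathcal Y}\le Cd^{\eta-2},\qquad\int U|\E|\le Cd^{-2n},\label{size}\\
\eps^{-1}c_0(\E)=\mu_1-n\mu_2A_\infty(\beta)\lambda^{-2n}+o(1),\label{c0}\\
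d^{2n+1}c_1(\E)=\mu_2B_\infty(\beta)+o(1).\label{c1}
\end{gather}
\end{lemma}

\begin{proof}
Outside $B_{d/4}$ we use $K\le(1+|\xi|/d)^a$, \eqref{sum} and \eqref{tail}. They give
\[|\E|\le CU^{p_*}(|\xi|/d)^{2-\eta}\le Cd^{\eta-2}W,\qquad\text{hence}\qquad\int_{|\xi|\ge d/4}U|\E|\le Cd^{-2n-2}.\]

Inside $B_{d/4}$ we have $\widehat w=U+\sigma\asymp U$, where $\sigma=\phi+U^*+\phi^*$ and $|\phi^*|\le Cd^{-2n-3/2}$. Moreover $|\log\widehat w|\le C\log d$ and $|K-1|\le C|\xi|/r$. Taylor's formula in $\sigma/U$ and $\eps$ gives
\[K\widehat w^{\,p}=U^{p_*}+V\sigma+\eps U^{p_*}\log U+O\Big(U^{p_*-2}\sigma^2+U^{p_*}\big(\eps^2\log^2d+|\xi|/r\big)\Big).\]
The errors satisfy
\begin{gather*}
U^{p_*-2}\sigma^2\le Cd^{-3/2}V|\phi|+Cd^{-2n}V(\lx/d)^{2n},\\
U^{p_*}\big(\eps^2\log^2d+|\xi|/r\big)\le Cd^{-2n-2}V.
\end{gather*}
Together with Lemma \ref{inter}, this shows that in $B_{d/4}$
\begin{equation}\label{inner}
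\E=V\big(Ad^{-2n}-Bd^{-2n-1}x_1\big)+\eps U^{p_*}\log U+\E',
\end{equation}
where
\[|\E'|\le Cd^{-3/2}V\big(|\phi|+d^{-2n}\lx^{3/2}\big).\]
Since $UV\le CW$ and $UV\lx^{3/2}\in L^1$, we get $\int_{B_{d/4}}U|\E'|\le Cd^{-2n-5/4}$. Since $V/W\le C\lx^{2n-2+\eta}$, each term of \eqref{inner} is at most $Cd^{\eta-2}W$. This proves \eqref{size}. It also shows that, up to $O(d^{-2n-5/4})$, the numbers $c_0(\E)$ and $c_1(\E)$ are obtained by integrating the explicit terms of \eqref{inner} over $B_{d/4}$.

Differentiating $\int U_\mu^{p_*}$, $\int U_\mu^{p_*+1}$ and $\int U_\mu^{p_*+1}\log U_\mu$ at $\mu=1$, we find
\[\int V\psi_0=-n\mu_2,\qquad\int U^{p_*}\psi_0\log U=\mu_1.\]
As $\psi_0$ is even in $z$ and $d^{-2n}=\eps\lambda^{-2n}$, this gives \eqref{c0}. The function $\psi_1$ is odd in $z$, so only the term with $x_1$ contributes to $c_1(\E)$. An integration by parts gives $\int Vx_1\psi_1=-\mu_2$, and \eqref{c1} follows.
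\end{proof}

\subsection{Existence of solutions}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\Pi_1$ and $\Pi_2$ be the nearest point projections of $\R$ onto $[1/\lambda_0,\lambda_0]$ and $[-1,1]$. On $\mathcal C\times[1/\lambda_0,\lambda_0]\times[-1,1]$ consider the map
\[(\phi,\lambda,\beta)\longmapsto\Big(\mathcal R\E,\ \Pi_1\big(\lambda-\eps^{-1}c_0(\E)\big),\ \Pi_2\big(\beta-d^{2n+1}c_1(\E)\big)\Big).\]
By Lemma \ref{lin} and \eqref{size},
\[\|\mathcal R\E\|_{\mathcal X}\le Cd^{\eta-2},\qquad\int W|\mathcal R\E|\le Cd^{-2n}.\]
Since $\eta<\frac12$, the map sends the set into itself when $\eps$ is small. Its image is precompact because $\mathcal R$ is compact.

The map is also continuous. At almost every $\xi$ the minimum of $|\gamma^k\xi|$ is attained at a single $k$, and this persists under small changes of $(\lambda,\beta)$. Hence, along a convergent sequence of arguments, $\E$ converges a.e. It stays bounded in $\mathcal Y$, so Lemma \ref{lin} a) and dominated convergence apply.

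Schauder's theorem now provides a fixed point. For small $\eps$, \eqref{c0} shows that $c_0(\E)<0$ at $\lambda=1/\lambda_0$ and $c_0(\E)>0$ at $\lambda=\lambda_0$. Likewise \eqref{c1} shows that $\pm c_1(\E)>0$ at $\beta=\pm1$. So at the fixed point neither $\lambda$ nor $\beta$ is an endpoint of its interval, and therefore $c_0(\E)=c_1(\E)=0$. This solves \eqref{red} and gives the required solution of \eqref{eq}.

The smallness required of $\eps$ depends only on $n$ and $a_1$. The last assertion of the theorem follows from $p_a=p_*+a/n$.
\end{proof}

\end{document}
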